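\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bp}{\mathbf{p}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Quantization of acceleration and sharp log-H\"older regularity of the density of states for three-dimensional magnetic operators}
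\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider three-dimensional periodic operators in a constant magnetic field whose flux vector is of Roth type, a condition of full measure. We extend the two basic theorems of Avila's global theory to these operators, which have no finite-dimensional transfer matrices. The complexified log-determinant is affine exactly where the operator is invertible, this happens almost everywhere, and the slopes are quantized. We deduce that the integrated density of states is log-H\"older continuous with every exponent below $3/2$, at all energies and couplings, both on $\Z^3$ and on $\R^3$. This is a non-perturbative improvement of the Craig--Simon exponent $1$. On the lattice, $3/2$ is optimal for this class of fluxes.
\end{abstract}

\section{Introduction and the Main Results}
The basic example for this paper is the three-dimensional Hofstadter operator on $\ell^2(\Z^3)$,
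\begin{equation}\label{def:Hof}
H=\sum_{j=1}^3\lambda_j\,(W_{e_j}+W_{-e_j}),\qquad \lambda_j>0,
\end{equation}
where
\begin{equation}\label{def:W}
(W_k\psi)(n)=e^{\pi i\,\theta\cdot(k\times n)}\psi(n-k),\qquad k,n\in\Z^3 .
\end{equation}
The \emph{flux vector} $\theta\in\R^3$ records the magnetic fluxes through the three faces of the unit cube. We have $W_k^*=W_{-k}$ and $W_kW_l=e^{\pi i\theta\cdot(k\times l)}W_{k+l}$. For the physics of this model, including the three-dimensional butterfly and quantum Hall effect, see \cite{KHW,KAKKO,BDG}.

More generally, let $a=\sum_{k\in\Z^3}a_k\otimes W_k$, where the $a_k$ are $m\times m$ matrices. Let $\Omega\subset\R^3$ be an open convex neighborhood of $0$. We say that $a$ is \emph{analytic on $\Omega$} if $\sum_k\|a_k\|e^{k\cdot y}<\infty$ for all $y\in\Omega$. Its complexification is
\begin{equation}\label{def:ay}
a_y:=\sum_{k\in\Z^3}e^{k\cdot y}\,a_k\otimes W_k,\qquad y\in\Omega .
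\end{equation}
Thus $y$ is an imaginary vector potential, as in \cite{HN}. The trace per unit volume, $\tau(a)=\Tr a_0$, extends to a faithful normal finite trace on the von Neumann algebra generated by these operators. Our main object is the logarithm of the Fuglede--Kadison determinant \cite{FK},
\begin{equation}\label{def:F}
F(y):=\tau(\log|a_y|)\in[-\infty,\infty).
\end{equation}
This function is convex (Lemma \ref{lm:curv}), so it is either finite on $\Omega$ or identically $-\infty$. In the first case we call $a$ \emph{non-degenerate}. It suffices for this that $a_y$ be invertible for one $y$. In particular, every nonzero operator of finite range with $m=1$ is non-degenerate, since one term dominates in \eqref{def:ay} when $y\to\infty$ in a generic direction.

For a self-adjoint $H$ of this form, the \emph{integrated density of states} (IDS) and its logarithmic potential are
\[
N(E):=\tau\big(1_{(-\infty,E]}(H)\big),\qquad L(E):=\int\log|E-E'|\,dN(E').
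\]
So $L(E)=F(0)$ for $a=H-E$.

These objects are familiar when only two generators are present. The operator $H=W_{e_1}+W_{-e_1}+\sum_j\hat v_jW_{je_2}$ represents the one-dimensional quasi-periodic Schr\"odinger operator with potential $v$ and frequency $\theta_3$. By the Thouless formula, $L$ is then the Lyapunov exponent and $F(0,y_2,0)$ is its complexification; see \cite{D} for the non-self-adjoint setting. Avila's global theory \cite{A}, extended to cocycles of higher rank in \cite{AJS}, rests on two facts. The complexified exponent is piecewise affine, and its slope, the \emph{acceleration}, is an integer. Moreover, where the exponent is positive, it is locally affine exactly when the cocycle is uniformly hyperbolic. We are concerned with the following two problems.
\begin{enumerate}
\item Does this structure survive for higher-dimensional operators, where there is no cocycle?
\item For such operators, can one improve on the general log-H\"older continuity of the IDS without a small or large parameter?
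\end{enumerate}

Concerning Problem 1, Duarte and Klein \cite{DK} showed that the main theorem of \cite{AJS} fails for cocycles with several frequencies. For one-dimensional operators of infinite range, finite-dimensional substitutes for the cocycle were constructed by Ge and Jitomirskaya \cite{GJ} for the cosine potential, and by Li, Wang, You and Zhou \cite{LWYZ} for small potentials. At zero flux, $F$ is the Ronkin function of the determinant of the symbol. The set where $a_y$ is not invertible is then the amoeba of that determinant, which typically has interior points, and $F$ is not affine there \cite{PR}.

Concerning Problem 2, Craig and Simon \cite{CS} proved for ergodic Schr\"odinger operators on $\Z^d$ that
\begin{equation}\label{eq:CS}
|N(E)-N(E')|\le C\Big(\log\frac1{|E-E'|}\Big)^{-\gamma}
\end{equation}
with $\gamma=1$. For $-\Delta+V$ on $\R^3$ with bounded $V$ and no magnetic field, Bourgain and Klein \cite{BK} obtained $\gamma=1/8$. For analytic quasi-periodic operators in one dimension, large deviation estimates for the cocycle give much more: H\"older continuity for one frequency and positive Lyapunov exponent, under arithmetic conditions \cite{GS1,GS2,HZ}. In higher dimensions, H\"older and weak H\"older estimates were proved in \cite{S,B,Liu,GYZ,CSZ,LWYZ}. All of these are perturbative; see the account in \cite[Section 1.2.2]{CSZ}. Apart from models which Aubry duality turns into a cocycle, we know of no non-perturbative improvement of \eqref{eq:CS} for a quasi-periodic operator in higher dimensions.

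We solve both problems for three-dimensional magnetic operators and almost every field. Let $\|\cdot\|_\T$ denote the distance to the integer lattice in the maximum norm. We say that $\theta\in\R^3$ is of \emph{Roth type} if for every $\varepsilon>0$ there is $c>0$ such that
\begin{equation}\label{def:Roth}
\|j\theta\|_\T\ge c\,j^{-\frac13-\varepsilon}\qquad\text{for all integers }j\ge1 .
\end{equation}
This holds for almost every $\theta$ by the Borel--Cantelli lemma. By Dirichlet's theorem in dimension two, it forces $1,\theta_1,\theta_2,\theta_3$ to be rationally independent. For algebraic $\theta$ this independence is also sufficient \cite{Sch}.

Our first result is a large deviation estimate in the variable $y$. We put $\|a_y^{-1}\|=\infty$ if $a_y$ is not invertible.

\begin{thm}\label{thm:LDT}
Let $\theta$ be of Roth type, and let $a$ be analytic on $\Omega$ and non-degenerate. For every compact $\mathcal K\subset\Omega$ and every $\varepsilon>0$ there is $C$ such that
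\[
\mes\big\{y\in\mathcal K:\ \|a_y^{-1}\|\ge e^{t}\big\}\le C\,t^{-\frac12+\varepsilon},\qquad t\ge1 .
\]
In particular, $a_y$ is invertible for all $y$ in an open subset of $\Omega$ of full measure.
\end{thm}

\begin{thm}\label{thm:global}
Under the assumptions of Theorem \ref{thm:LDT}, the following hold.
\begin{description}
\item[(a)] $a_y$ is invertible if and only if $F$ is affine in a neighborhood of $y$.
\item[(b)] At every such point, $\nabla F(y)\in\Z^3+\Z\theta$.
\item[(c)] Up to a relatively closed null set, $\Omega$ is the disjoint union of countably many open convex sets on which $F$ is affine, and $F$ is the supremum of these affine functions.
\end{description}
\end{thm}

\begin{rmk}
For self-adjoint $H$ and $a=H-E$, $E\in\R$, the function $F$ is even. So (a) says that $E\notin\spec H$ exactly when $F$ is constant near $0$. In contrast with the one-frequency case, the group in (b) is dense. All its elements occur as slopes for suitable $a$, by Theorem \ref{thm:Elliott} below.
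\end{rmk}

\begin{rmk}\label{rmk:dependent}
Theorem \ref{thm:LDT} is false whenever $1,\theta_1,\theta_2,\theta_3$ are rationally dependent. In that case there are linearly independent $k,l\in\Z^3$ with $\theta\cdot(k\times l)\in\Z$. Then $W_k$ and $W_l$ commute, and their joint spectrum is the whole torus. For $a=1+W_k+W_l$, the operator $a_y$ is not invertible when $1,e^{k\cdot y},e^{l\cdot y}$ are the sides of a triangle. One-dimensional operators with two frequencies belong to this case.
\end{rmk}

Here are two concrete consequences of Theorem \ref{thm:LDT}. Both fail at zero flux.

\begin{cor}\label{cor:examples}
Let $\theta$ be of Roth type.
\begin{description}
\item[(a)] For $H$ as in \eqref{def:Hof} and almost every $y\in\R^3$, the spectrum of the non-self-adjoint operator $H_y$ has zero area.
\item[(b)] For almost every $(\lambda_0,\dots,\lambda_3)\in(0,\infty)^4$, the operator $a=\lambda_0+\sum_{j=1}^3\lambda_jW_{e_j}$ is invertible. Equivalently, the diamond lattice Hamiltonian $\left(\begin{smallmatrix}0&a\\a^*&0\end{smallmatrix}\right)$ has a spectral gap at zero.
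\end{description}
\end{cor}

We turn to Problem 2.

\begin{thm}\label{thm:IDS}
Let $\theta$ be of Roth type, and let $H$ be self-adjoint and analytic on $\Omega$. Let $I$ be a compact interval such that $H-E$ is non-degenerate for all $E\in I$. For every $\varepsilon>0$ there is $C$ such that, for $E,E'\in I$ with $0<|E-E'|<1/2$,
\begin{align}
|N(E)-N(E')|&\le C\Big(\log\frac1{|E-E'|}\Big)^{-\frac32+\varepsilon},\label{eq:modN}\\
|L(E)-L(E')|&\le C\Big(\log\frac1{|E-E'|}\Big)^{-\frac12+\varepsilon}.\label{eq:modL}
\end{align}
\end{thm}

The hypothesis on $I$ is automatic for \eqref{def:Hof}, and for every non-constant $H$ of finite range with $m=1$. The theorem also covers two-dimensional quasi-periodic Schr\"odinger operators in a magnetic field,
\begin{equation}\label{def:2D}
\begin{aligned}
(H(x)\psi)(n)={}&\psi(n-e_1)+\psi(n+e_1)+e^{-2\pi i\alpha n_1}\psi(n-e_2)+e^{2\pi i\alpha n_1}\psi(n+e_2)\\
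&+\lambda v(x+n\cdot\omega)\psi(n),\qquad n\in\Z^2,\ x\in\T .
\end{aligned}
\end{equation}
Here the estimate is uniform in the coupling.

\begin{cor}\label{cor:2D}
Let $(\alpha,\omega_1,\omega_2)$ be of Roth type, and let $v:\T\to\R$ be analytic and non-constant. Then the IDS of \eqref{def:2D} satisfies \eqref{eq:modN} for all $\lambda\in\R$ and all energies, with $C=C(\alpha,\omega,v,\varepsilon)$ independent of $\lambda$.
\end{cor}

Next we consider the Bloch electron in the continuum,
\begin{equation}\label{def:cont}
\mathcal H=(-i\nabla-\bA)^2+V\quad\text{on }L^2(\R^3),\qquad \bA(x)=\tfrac12\,\bB\times x .
\end{equation}
Its IDS is $N(E)=\Tr\big(\chi1_{(-\infty,E]}(\mathcal H)\chi\big)$, where $\chi$ is the indicator function of $[0,1)^3$. Its complexification is $\mathcal H_y=(-i\nabla-\bA+iy)^2+V$, on the domain of $\mathcal H$. For rational flux one can use Floquet theory, see for example \cite{FS}. That tool is not available here.

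\begin{thm}\label{thm:cont}
Let $\bB/2\pi$ be of Roth type, and let $V$ be real, continuous and $\Z^3$-periodic.
\begin{description}
\item[(a)] For every $E\in\C$, the operator $\mathcal H_y-E$ has a bounded inverse for almost every $y\in\R^3$.
\item[(b)] The IDS of $\mathcal H$ satisfies \eqref{eq:modN} on every compact interval.
\end{description}
\end{thm}

Finally, the exponent $3/2$ in Theorem \ref{thm:IDS} cannot be increased.

\begin{thm}\label{thm:sharp}
There are a vector $\theta$ of Roth type, a non-constant self-adjoint $H$ of finite range with $m=1$, a constant $c>0$ and a sequence $\eta_s\downarrow0$ such that
\[
N(\eta_s)-N(-\eta_s)\ge c\,\big(\log(1/\eta_s)\big)^{-3/2}.
\]
\end{thm}

\begin{rmk}
The flux in Theorem \ref{thm:sharp} is specially chosen. We do not know whether a fixed model, such as \eqref{def:Hof}, has a better modulus for almost every $\theta$. Our results also say nothing about \eqref{def:2D} with $\alpha=0$; compare Remark \ref{rmk:dependent}.
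\end{rmk}

The proofs use no multi-scale analysis. We regularize $F$ at a level $\eta$ and bound the Riesz mass of the resulting convex function, uniformly in $\eta$. The density of this mass dominates the squared Sobolev $H^1$ seminorm of the spectral cutoff $\eta^2(a_y^*a_y+\eta^2)^{-1}$. (For spectral projections, this seminorm measures the localization length in \cite{BES}.) For commuting variables, $H^1$ does not control the supremum norm in dimension three. For flux of Roth type it does, because the critical Sobolev index drops from $3/2$ to at most $3/4$. Hence, if $|a_y|$ has any spectrum below $\eta$, the cutoff has a definite trace. Every scale $\eta$ then lowers $F$ by a definite amount, which cannot go on for long.

The paper is arranged as follows. Section \ref{sec:lemmas} states the technical lemmas. In Section \ref{sec:LDT} we use them to prove Theorems \ref{thm:LDT} and \ref{thm:global} and Corollary \ref{cor:examples}. The lemmas are proved in Section \ref{sec:proofs}, and the results on the IDS in Section \ref{sec:IDS}. Two auxiliary estimates are deferred to the appendices.

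\section{Useful lemmas}\label{sec:lemmas}
Throughout, $a$ is analytic on $\Omega$, and $B(y,r)$ is a closed Euclidean ball. For $f=\sum_k\hat f(k)\otimes W_k$ we write
\[
\|f\|_2^2=\tau(f^*f)=\sum_k\|\hat f(k)\|_{HS}^2 .
\]
Let $\sigma(y)=\min\spec|a_y|$, a locally Lipschitz function. In a finite von Neumann algebra a left invertible element is invertible, so $\|a_y^{-1}\|=1/\sigma(y)$. For $t\ge0$ define
\begin{align*}
F_t(y)&:=\tfrac12\,\tau\log\big(a_y^*a_y+e^{-2t}\big),\\
f_t(y)&:=e^{-2t}\big(a_y^*a_y+e^{-2t}\big)^{-1},\\
g_t(y)&:=F_t(y)-F(y).
\end{align*}
By the spectral theorem, $0\le f_t\le1$, the functions $F_t$ decrease to $F_\infty:=F$, and
\begin{equation}\label{eq:basic}
\partial_tF_t=-\tau(f_t),\qquad g_t=-\tfrac12\tau\log(1-f_t),\qquad
\|f_t(y)\|\ge\tfrac12\iff\sigma(y)\le e^{-t}.
\end{equation}

\subsection{Estimates of the Riesz mass of $F_t$}
The identity below comes from the computation which shows that the logarithm of the Fuglede--Kadison determinant is subharmonic \cite{Br}. What matters for us is its consequence \eqref{eq:energy}.

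\begin{lm}\label{lm:curv}
Let $\eta=e^{-t}$, $G=(a_y^*a_y+\eta^2)^{-1}$ and $\tilde G=(a_ya_y^*+\eta^2)^{-1}$. For every direction $u\in\R^3$,
\begin{equation}\label{eq:curv}
\partial_u^2F_t(y)=2\eta^2\,\big\|\tilde G^{1/2}(\partial_ua_y)\,G^{1/2}\big\|_2^2 .
\end{equation}
In particular $F_t$ and $F$ are convex. The Fourier coefficients of $f=f_t(y)$ satisfy
\begin{equation}\label{eq:energy}
\sum_{k\in\Z^3}|k|^2\,\|\hat f(k)\|_{HS}^2\le2\,\Delta F_t(y).
\end{equation}
\end{lm}

Our quantitative estimates depend on $a$ only through $m$ and two numbers $\rho,K>0$ such that
\begin{equation}\label{eq:norm}
B(y_0,4\rho)\subset\Omega,\qquad \sup_{y\in B(y_0,4\rho)}\|a_y\|\le K,\qquad F(y_0)\ge-K .
\end{equation}
If $a$ is non-degenerate, such numbers exist for every $y_0\in\Omega$. The next lemma is an elementary convex analogue of the bound for the Riesz mass by a difference of suprema, see \cite[Lemma 2.2]{GS2} and \cite{HZ}.

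\begin{lm}\label{lm:mass}
Assume \eqref{eq:norm}. There is $\Lambda=\Lambda(m,\rho,K)$ such that, on $B(y_0,3\rho)$, all the functions $F_t$, $0\le t\le\infty$, are $\Lambda$-Lipschitz and $0\le g_t\le\Lambda\rho$. For $t<\infty$ and every ball $B\subset B(y_0,3\rho)$ of radius $r$,
\begin{equation}\label{eq:mass}
\frac1{\mes B}\int_B\Delta F_t\,dy\le\frac{3\Lambda}{r}.
\end{equation}
\end{lm}

\subsection{Operator norms under the Roth condition}
The next lemma carries the arithmetic information. For arbitrary $\theta$ it holds with $\kappa=3/2$. That is the usual Nikolskii inequality, and it corresponds to the usual Sobolev embeddings on quantum tori \cite{XXY,RST}.

\begin{lm}\label{lm:Nik}
Let $\theta$ be of Roth type and $\kappa>3/4$. There is $C=C(\theta,\kappa)$ such that, for every integer $R\ge1$ and every $f=\sum_{|k|_\infty\le R}\hat f(k)\otimes W_k$,
\[
\|f\|\le C R^{\kappa}\|f\|_2 .
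\]
\end{lm}

\subsection{A lower bound for $\tau(f_t)$}
Lemmas \ref{lm:curv} and \ref{lm:Nik} combine into the following inequality.

\begin{lm}\label{lm:key}
Let $\theta$ be of Roth type and $p>3$. There is $c_0=c_0(\theta,p)>0$ such that, for all $y\in\Omega$ and $t\ge0$,
\begin{equation}\label{eq:key1}
\sigma(y)\le e^{-t}\quad\Longrightarrow\quad\tau(f_t(y))\ge c_0\big(1+\Delta F_t(y)\big)^{-p}.
\end{equation}
Without any condition on $\sigma(y)$,
\begin{equation}\label{eq:key2}
\tau(f_t(y))\ge\min\Big\{g_t(y),\ c_0\big(1+\Delta F_t(y)\big)^{-p}\Big\}.
\end{equation}
\end{lm}

\section{Large deviation estimates and quantization}\label{sec:LDT}
In this section $\theta$ is of Roth type and $p>3$ is fixed. Note that $\frac1{p-1}\to\frac12$ and $\frac p{p-1}\to\frac32$ as $p\downarrow3$.

\subsection{Preparation}
We first find the rate at which $F_t$ converges to $F$.

\begin{prop}\label{prop:rate}
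Assume \eqref{eq:norm}. There is $C=C(\theta,p,m,\rho,K)$ such that, for all $y\in B(y_0,2\rho)$ and $t>0$,
\begin{equation}\label{eq:rate}
g_t(y)\le C\,t^{-\frac1{p-1}}\qquad\text{and}\qquad
\tau\big(1_{[0,e^{-2t}]}(|a_y|)\big)\le C\,t^{-\frac p{p-1}}.
\end{equation}
\end{prop}

\begin{proof}
Fix $y_1\in B(y_0,2\rho)$ and $t>0$. Put
\[
\gamma=g_t(y_1)\in(0,\Lambda\rho],\qquad r=\frac{\gamma}{4\Lambda},\qquad B=B(y_1,r)\subset B(y_0,3\rho).
\]
Each $g_s$ is $2\Lambda$-Lipschitz on $B$, so
\begin{equation}\label{eq:osc}
|g_s(y)-g_s(y_1)|\le\gamma/2\qquad\text{for }y\in B,\ s\ge0 .
\end{equation}
Let $s\le t$. Then $g_s\ge g_t\ge\gamma/2$ on $B$. By \eqref{eq:mass} and Markov's inequality, $\Delta F_s\le6\Lambda/r=24\Lambda^2/\gamma$ on at least half of $B$. Hence \eqref{eq:key2} gives
\[
\frac1{\mes B}\int_B\tau(f_s)\,dy\ge\frac12\min\Big\{\frac\gamma2,\ c_0\Big(1+\frac{24\Lambda^2}\gamma\Big)^{-p}\Big\}\ge c_1\gamma^p,
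\]
where the last step uses $\gamma\le\Lambda\rho$. We integrate over $s\in[t/2,t]$. By \eqref{eq:basic} and \eqref{eq:osc},
\[
\frac{c_1}2\,t\,\gamma^p\le\frac1{\mes B}\int_B(g_{t/2}-g_t)\,dy\le g_{t/2}(y_1)+\frac\gamma2\le2g_{t/2}(y_1).
\]
In terms of $\varphi(t)=t^{1/(p-1)}g_t(y_1)$, this reads
\[
\varphi(t)^p\le C_1\,\varphi(t/2)\qquad\text{for all }t>0 .
\]
Let $C=\max\{\Lambda\rho,\,C_1^{1/(p-1)}\}$. Then $\varphi\le C$ on $(0,1]$. If $\varphi\le C$ on $(0,2^j]$, then $\varphi^p\le C_1C\le C^p$ on $(0,2^{j+1}]$. This proves the first inequality. The second follows from
\[
g_t(y)=\tfrac12\,\tau\log\big(1+e^{-2t}|a_y|^{-2}\big)\ge t\;\tau\big(1_{[0,e^{-2t}]}(|a_y|)\big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:LDT}}
By compactness we may assume that $\mathcal K=B(y_0,2\rho)$ and that \eqref{eq:norm} holds. Let $S=\{y\in\mathcal K:\sigma(y)\le e^{-t}\}$, and suppose $\mes S>0$. For $s\le t$, the estimate \eqref{eq:key1} at level $s$ applies at every point of $S$. Also $\int_S\Delta F_s\le C$, by \eqref{eq:mass} and $\Delta F_s\geq 0$. Jensen's inequality gives
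\[
\frac1{\mes S}\int_S\tau(f_s)\,dy\ge c_0\Big(1+\frac C{\mes S}\Big)^{-p}\ge c\,(\mes S)^p .
\]
Integrating over $s\in[t/2,t]$ and using Proposition \ref{prop:rate}, we get
\[
\frac c2\,t\,(\mes S)^p\le\sup_{\mathcal K}g_{t/2}\le C\,t^{-\frac1{p-1}}.
\]
Thus $\mes S\le Ct^{-1/(p-1)}$, and it remains to take $p$ close to $3$. Letting $t\to\infty$ shows that the open set $\{\sigma>0\}$ has full measure. \qed

\subsection{Proof of Theorem \ref{thm:global}}
\subsubsection{Proof of part (a)}
Suppose that $a_{y_1}$ is invertible. On a ball around $y_1$ the function $\sigma$ is bounded below. On that ball $F_t\to F$ uniformly, and the Hessian of $F_t$ is $O(e^{-2t})$ by \eqref{eq:curv}. So $F$ is affine there.

Conversely, suppose that $F$ is affine on an open ball $U$ centered at $y_1$, and that $\sigma(y_1)=0$. On $U$ the function $g_t$ is convex and non-negative, and $\Delta g_t=\Delta F_t$. By Theorem \ref{thm:LDT} there is a closed tetrahedron in $U$, with $y_1$ in its interior, such that $a_y$ is invertible at the four vertices. At the vertices we have $g_t\le Ce^{-2t}$. By convexity,
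\begin{equation}\label{eq:tetra}
0\le g_t\le Ce^{-2t}\qquad\text{on the whole tetrahedron.}
\end{equation}
By convexity again, $|\nabla g_t|\le Ce^{-2t}$ on a fixed neighborhood of $y_1$.

Since $\sigma$ is Lipschitz and vanishes at $y_1$, there is $c>0$ such that $\sigma\le e^{-t}$ on $B(y_1,ce^{-t})$ for large $t$. By the divergence theorem, the average of $\Delta F_t$ over this ball is $O(e^{-t})$. So for large $t$ the ball contains a point $y$ with $\Delta F_t(y)\le1$. At this point $\tau(f_t(y))\ge2^{-p}c_0$, by \eqref{eq:key1}. On the other hand, \eqref{eq:basic} and \eqref{eq:tetra} give $\tau(f_t(y))\le2g_t(y)\le2Ce^{-2t}$. This is a contradiction for large $t$. \qed

\subsubsection{Proof of parts (b) and (c)}
Let $\mathcal A_\theta$ be the $C^*$-algebra generated by the $W_k$, with the derivations $\delta_jW_k=k_jW_k$. We use the degree one part of Elliott's computation of the Chern character of $\mathcal A_\theta$.

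\begin{thm}[{\cite{E}; see also \cite[Section 5.7]{PS}}]\label{thm:Elliott}
Let $u$ be an invertible matrix over $\mathcal A_\theta$ with rapidly decreasing Fourier coefficients. The vector $\big(\tau(u^{-1}\delta_ju)\big)_{j=1}^3$ depends only on the class of $u$ in $K_1(\mathcal A_\theta)\cong\Z^4$. The resulting homomorphism has range $\Z^3+\Z\theta$.
\end{thm}

By \eqref{def:ay} we have $\partial_{y_j}a_y=\delta_ja_y$, so
\[
\partial_{y_j}F_t(y)=\Re\tau\big((a_y^*a_y+e^{-2t})^{-1}a_y^*\,\delta_ja_y\big).
\]
On the set where $a_y$ is invertible, this converges locally uniformly to $\Re\tau(a_y^{-1}\delta_ja_y)$. Part (b) follows.

If an affine function $\ell$ agrees with the convex function $F$ on a non-empty open set, then $\ell\le F$ on $\Omega$, and $\{F=\ell\}$ is convex. Two such functions with the same slope coincide, so by (a) and (b) there are countably many. The interiors of the sets $\{F=\ell\}$ are disjoint. By (a) their union is $\{\sigma>0\}$, which has full measure. The supremum of these functions $\ell$ is convex and finite, hence continuous, and it equals $F$ on a dense set. This proves (c). \qed

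\subsection{Proof of Corollary \ref{cor:examples}}
The set $\{(E,y)\in\C\times\R^3:E\in\spec H_y\}$ is closed. For each $E$ its section is null, by Theorem \ref{thm:LDT}. Fubini's theorem gives (a). For (b), apply Theorem \ref{thm:LDT} to $1+\sum_jW_{e_j}$ and put $y_j=\log(\lambda_j/\lambda_0)$. \qed

\section{The proofs of the lemmas}\label{sec:proofs}
\subsection{Proof of Lemma \ref{lm:curv}}
The series \eqref{def:ay} defines a holomorphic function on $\Omega+i\R^3$. Let $X$ be the position operator on $\ell^2(\Z^3)$, and let $\alpha_\xi$ denote conjugation by $e^{i\xi\cdot X}$, $\xi\in\R^3$. Then $\alpha_\xi(W_k)=e^{i\xi\cdot k}W_k$. Hence $\alpha_\xi$ preserves $\tau$, and $a_{y+i\xi}=\alpha_\xi(a_y)$.

For small $z\in\C$ put $A(z)=a_{y+zu}$. By the invariance just noted,
\[
\Phi(z):=\tau\log\big(A(z)^*A(z)+\eta^2\big)=2F_t\big(y+(\Re z)u\big).
\]
So $\partial_{\bar z}\partial_z\Phi(0)=\frac12\partial_u^2F_t(y)$. On the other hand, $\partial_z\Phi=\tau\big((A^*A+\eta^2)^{-1}A^*A'\big)$. Write $A=a_y$ and $b=\partial_ua_y$ for the values of $A$ and $A'$ at $z=0$. Then
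\[
\partial_{\bar z}\partial_z\Phi(0)=\tau(Gb^*b)-\tau(Gb^*AGA^*b)=\eta^2\,\tau(Gb^*\tilde Gb),
\]
because $1-AGA^*=\eta^2\tilde G$. This is \eqref{eq:curv}.

Now let $u=e_j$. Differentiating $\alpha_\xi(f)=\eta^2(a_{y+i\xi}^*a_{y+i\xi}+\eta^2)^{-1}$ in $\xi_j$ at $\xi=0$, we obtain
\[
\sum_kk_j\hat f(k)\otimes W_k=-\eta^2G(A^*b-b^*A)G .
\]
Since $GA^*=A^*\tilde G$,
\[
\eta^2GA^*bG=\big(A^*\tilde G^{1/2}\big)\big(\eta\,\tilde G^{1/2}bG^{1/2}\big)\big(\eta G^{1/2}\big),
\]
and the two outer factors are contractions. The term $\eta^2Gb^*AG$ is the adjoint of this one. Therefore
\[
\sum_kk_j^2\,\|\hat f(k)\|_{HS}^2\le4\eta^2\|\tilde G^{1/2}bG^{1/2}\|_2^2=2\,\partial_{y_j}^2F_t(y).
\]
Summing over $j$ gives \eqref{eq:energy}. \qed

\subsection{Proof of Lemma \ref{lm:mass}}
Let $D=\frac m2\log(K^2+1)+K$. For $0\le t\le\infty$ we have $F_t\le D-K$ on $B(y_0,4\rho)$, and $F_t(y_0)\ge-K$. So $F_t-F_t(y_0)\le D$ on this ball. By convexity,
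\[
F_t(y)-F_t(y_0)\ge F_t(y_0)-F_t(2y_0-y)\ge-D .
\]
A convex function with oscillation at most $2D$ on $B(y_0,4\rho)$ is Lipschitz on $B(y_0,3\rho)$, with constant $\Lambda:=2D/\rho$. Also $g_t\le(D-K)+(K+D)=\Lambda\rho$. Finally, the divergence theorem gives $\int_B\Delta F_t\le4\pi r^2\Lambda$, which is \eqref{eq:mass}. \qed

\subsection{Proof of Lemma \ref{lm:Nik}}
The squared norm of an operator matrix is at most the sum of the squared norms of its entries, so we may take $m=1$. We may also assume that $R$ is large. Below, $o(1)$ denotes quantities that depend only on $\theta$ and $R$ and tend to $0$ as $R\to\infty$.

\subsubsection{A rational approximation}
Let $q$ be the least positive integer with $\|q\theta\|_\T\le q/R^2$, and let $\bp\in\Z^3$ be a point closest to $q\theta$. Then $\beta:=\bp/q$ satisfies
\begin{equation}\label{eq:beta}
|\theta-\beta|_\infty\le R^{-2}.
\end{equation}
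By minimality, $q$ and the coordinates of $\bp$ have no common divisor. We claim that
\begin{equation}\label{eq:q}
q=R^{\frac32+o(1)}.
\end{equation}
The lower bound is immediate from \eqref{def:Roth}. For the upper bound, fix $\delta>0$ and let $M=\lceil R^{1/2+\delta}\rceil$. Dirichlet's theorem gives $1\le j\le M^3$ with $\|j\theta\|_\T\le1/M$, and \eqref{def:Roth} forces $j\ge M^{3-o(1)}$. So $1/M\le j/R^2$ for large $R$, and $q\le j\le M^3$. This proves \eqref{eq:q}.

Let $\Gamma=q\Z^3+\Z\bp$, a sublattice of $\Z^3$ of index $q^2$. Next we show that
\begin{equation}\label{eq:count}
J:=\#\{k\in\Gamma:\ |k|_\infty\le2R\}\le R^{o(1)}.
\end{equation}
Each such $k$ is congruent modulo $q\Z^3$ to $j\bp$ for some $0\le j<q$. Since $q>4R$, the integer $j$ determines $k$. Moreover,
\[
\|j\theta\|_\T\le\frac{2R}q+\frac q{R^2}\le R^{-\frac12+o(1)}.
\]
By \eqref{def:Roth}, two distinct integers $j$ with this property differ by at least $R^{3/2-o(1)}$. Together with \eqref{eq:q}, this gives \eqref{eq:count}.

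\subsubsection{The estimate at rational flux}
Let $W_k^\beta$ be the operators \eqref{def:W} with $\beta$ in place of $\theta$, and let $f^\beta=\sum_k\hat f(k)W_k^\beta$. We have
\begin{equation}\label{eq:comm}
W_k^\beta W_l^\beta=e^{2\pi i(\bp\times k)\cdot l/q}\,W_l^\beta W_k^\beta .
\end{equation}
So $W_k^\beta$ is central exactly when $\bp\times k\equiv0\pmod q$. This is equivalent to $k\in\Gamma$. Indeed, choose $w\in\Z^3$ with $w\cdot\bp\equiv1\pmod q$. Then $w\times(\bp\times k)\equiv(w\cdot k)\bp-k\pmod q$, which gives one implication, and the other is clear.

Let $\pi$ be an irreducible representation of $\mathcal A_\beta$. The operators $\pi(W_k^\beta)$, $k\in\Gamma$, are scalars, so $\pi(\mathcal A_\beta)$ is spanned by $q^2$ elements. Hence $\pi$ has dimension at most $q$. By \eqref{eq:comm}, $\Tr\pi(W_k^\beta)=0$ for $k\notin\Gamma$. It follows that
\[
\|\pi(f^\beta)\|^2\le\Tr\big(\pi(f^\beta)^*\pi(f^\beta)\big)\le q\sum_{k-l\in\Gamma}|\hat f(k)|\,|\hat f(l)|\le qJ\,\|f\|_2^2 .
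\]
Taking the supremum over $\pi$, we obtain
\begin{equation}\label{eq:rational}
\|f^\beta\|\le R^{\frac34+o(1)}\|f\|_2 .
\end{equation}

\subsubsection{Return to the flux $\theta$}
With $h=\theta-\beta$, the matrix elements of the two operators are related by
\begin{equation}\label{eq:kernel}
f(n,n')=\hat f(n-n')\,e^{\pi i\theta\cdot(n\times n')}=f^\beta(n,n')\,e^{\pi ih\cdot(n\times n')}.
\end{equation}
Partition $\Z^3$ into cubes of side $R$. The block $1_Qf1_{Q'}$ vanishes unless $Q$ and $Q'$ are equal or adjacent, so $\|f\|\le27\sup\|1_Qf1_{Q'}\|$, the supremum being over such pairs. Fix a pair and a point $n_0\in Q$. Write $n=n_0+u\in Q$ and $n'=n_0+u'\in Q'$, where $|u|_\infty\le R$ and $|u'|_\infty\le2R$. Then
\[
h\cdot(n\times n')=h\cdot(u\times n_0)+h\cdot(n_0\times u')+h\cdot(u\times u').
\]
The first two terms amount to multiplying the block by diagonal unitaries. The third is a sum of six terms $\pm h_iu_ju'_l$. Entrywise multiplication by one of these is multiplication by diagonal matrices on the left and on the right. By \eqref{eq:beta}, it increases the operator norm by a factor of at most $2$. Expanding the exponential in a power series gives $\|1_Qf1_{Q'}\|\le e^{12\pi}\|f^\beta\|$. The lemma now follows from \eqref{eq:rational}. \qed

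\subsection{Proof of Lemma \ref{lm:key}}
Let $\kappa=p/(p+1)\in(3/4,1)$ and $f=f_t(y)$. Given an integer $R\ge1$, split the Fourier series of $f$ into the part $|k|_\infty\le R$ and the shells $2^jR<|k|_\infty\le2^{j+1}R$, $j\ge0$. By \eqref{eq:energy}, the $j$-th shell has $\|\cdot\|_2$ norm at most $(2^jR)^{-1}(2\Delta F_t(y))^{1/2}$. We apply Lemma \ref{lm:Nik} to each piece. Since $\kappa<1$, the sum converges in norm, and
\[
\|f\|\le CR^\kappa\|f\|_2+CR^{\kappa-1}\big(\Delta F_t(y)\big)^{1/2}.
\]
Choose $R\le C'(1+\Delta F_t(y))^{1/(2-2\kappa)}$ so that the last term is at most $1/4$. If $\sigma(y)\le e^{-t}$, then $\|f\|\ge1/2$. As $0\le f\le1$, we conclude that
\[
\tau(f)\ge\|f\|_2^2\ge(4C)^{-2}R^{-2\kappa}\ge c_0\big(1+\Delta F_t(y)\big)^{-\kappa/(1-\kappa)}.
\]
This is \eqref{eq:key1}. If $\sigma(y)>e^{-t}$, then $\|f\|<1/2$, and $g_t(y)=-\frac12\tau\log(1-f)\le\tau(f)$. The two cases together give \eqref{eq:key2}. \qed

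\section{Sharp log-H\"older continuity}\label{sec:IDS}
We will use the following observation several times. If $2y\in\Omega$ and $a_y$ is invertible, then by convexity
\begin{equation}\label{eq:lower}
F(0)\ge2F(y)-F(2y)\ge-2m\log\|a_y^{-1}\|-m\log\|a_{2y}\| .
\end{equation}

\subsection{Proof of Theorem \ref{thm:IDS}}
Let $E_0\in I$. By Theorem \ref{thm:LDT} there is $y$ such that $2y\in\Omega$ and $H_y-E_0$ is invertible. By \eqref{eq:lower}, $L$ is bounded below near $E_0$. Since $I$ is compact, \eqref{eq:norm} holds for $a=H-E$ and $y_0=0$, with $\rho$ and $K$ independent of $E\in I$.

Let $\eta=|E-E'|$ and $t=\frac12\log(1/\eta)$. Then $|N(E)-N(E')|\le\tau\big(1_{[0,\eta]}(|H-E|)\big)$, and \eqref{eq:modN} follows from the second inequality in \eqref{eq:rate}. The function
\[
E\mapsto\tfrac12\int\log\big((E-x)^2+e^{-2t}\big)\,dN(x)
\]
is Lipschitz with constant $me^t$. So the first inequality in \eqref{eq:rate} gives
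\[
|L(E)-L(E')|\le m\eta^{1/2}+2Ct^{-\frac1{p-1}},
\]
which implies \eqref{eq:modL}. \qed

\subsection{Proof of Corollary \ref{cor:2D}}
The operators
\[
\psi(n)\mapsto\psi(n-e_1),\qquad \psi(n)\mapsto e^{-2\pi i\alpha n_1}\psi(n-e_2),\qquad \psi(n)\mapsto e^{2\pi i(x+n\cdot\omega)}\psi(n)
\]
satisfy the commutation relations of $W_{e_1},W_{e_2},W_{e_3}$ with $\theta=(-\omega_2,\omega_1,\alpha)$, which is of Roth type. The functional $\int_\T\langle\delta_0,\cdot\,\delta_0\rangle\,dx$ vanishes on all their non-constant monomials. Comparing moments, we see that \eqref{def:2D} has the same IDS as
\[
H=W_{e_1}+W_{-e_1}+W_{e_2}+W_{-e_2}+\lambda\sum_j\hat v_jW_{je_3}.
\]
This operator is analytic on a slab $\Omega=\{|y_3|<\rho_0\}$.

Put $a=(H-E)/\max(1,|\lambda|)$. We only need to consider $|E|\le5+|\lambda|\,\|v\|_\infty$. Then $\|a_y\|$ is bounded on compact subsets of $\Omega$, uniformly in $\lambda$ and $E$. It remains to bound $F(0)$ from below. We use the argument of Sorets and Spencer \cite{SS}, in the way it is used in \cite{HZ} to make the Riesz mass independent of the coupling.

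Since $v$ is non-constant, each function $v-e$ has isolated zeros. By compactness there is $\varepsilon_0>0$ with the following property: for each real $e$ with $|e|\le5+\|v\|_\infty$, there is $|y_3|\le\rho_0/4$ such that
\[
\min_{x\in\T}\Big|\sum_j\hat v_je^{jy_3}e^{2\pi ijx}-e\Big|\ge\varepsilon_0 .
\]
If $|\lambda|\ge\lambda_0:=\max(1,8/\varepsilon_0)$, take $e=E/\lambda$ and $y=(0,0,y_3)$. Then $\|a_y^{-1}\|\le2/\varepsilon_0$. If $|\lambda|<\lambda_0$, take $y=(s,0,0)$ with $s=s(v)$ large. Then the term $e^sW_{e_1}$ dominates, and $\|a_y^{-1}\|\le1$.

In both cases \eqref{eq:lower} gives $F(0)\ge-C(v)$. Thus Proposition \ref{prop:rate} holds with a constant independent of $\lambda$ and $E$. Since $1_{[0,\eta]}(|H-E|)\le1_{[0,\eta]}(|a|)$, the corollary follows. \qed

\subsection{Proof of Theorem \ref{thm:cont}}
We reduce $\mathcal H$ to a lattice operator with finitely many components. Non-degeneracy will come from the following version of Thomas' estimate \cite{T}, which is proved in Appendix \ref{app:Thomas}.

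\begin{prop}\label{prop:Thomas}
Under the assumptions of Theorem \ref{thm:cont}, for every $E\in\C$ there is $y\in\R^3$ such that $\mathcal H_y-E$ has a bounded inverse.
\end{prop}

Fix $E_0\in\C$, let $y_*$ be such a point for $E_0$, and fix any $Y>2|y_*|$.

\subsubsection{Reduction to the lattice}
For $z\in\C^3$ we have $\mathcal H_z-\mathcal H=2iz\cdot(-i\nabla-\bA)-z\cdot z$. Choose $\mu$ so large that $\mathcal H+\mu\ge1$, and that $\mathcal R:=(\mathcal H+\mu)^{-1}$ satisfies $\|(\mathcal H_z-\mathcal H)\mathcal R\|\le1/2$ for $|z|\le Y+1$. For these $z$, the operator $(\mathcal H_z+\mu)^{-1}$ is holomorphic in $z$ and has norm at most $2$. Between compactly supported functions,
\begin{equation}\label{eq:CT}
(\mathcal H_z+\mu)^{-1}=e^{z\cdot x}\,\mathcal R\,e^{-z\cdot x},
\end{equation}
since this holds for imaginary $z$. This is the Combes--Thomas argument \cite{CT}.

The magnetic translations $(T_k\psi)(x)=e^{i\bA(k)\cdot x}\psi(x-k)$, $k\in\Z^3$, commute with $\mathcal H$, and $T_kT_l=e^{\frac i2\bB\cdot(k\times l)}T_{k+l}$. Let $\mathfrak h=L^2([0,1)^3)$. We identify $L^2(\R^3)$ with $\mathfrak h\otimes\ell^2(\Z^3)$ by the unitary map $\psi\mapsto(\chi T_{-n}\psi)_{n\in\Z^3}$. The matrix elements of $\mathcal R$ are
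\[
\chi T_{-n}\mathcal RT_{n'}\chi=e^{-\frac i2\bB\cdot(n\times n')}\,\mathcal R_{n-n'},\qquad \mathcal R_k:=\chi\mathcal RT_{-k}\chi .
\]
Comparing with \eqref{eq:kernel}, we find $\mathcal R=\sum_k\mathcal R_k\otimes W_k$, with $\theta=-\bB/2\pi$. Each $\mathcal R_k$ is compact by Rellich's theorem, and $\|\mathcal R_k\|\le Ce^{-(Y+1)|k|}$ by \eqref{eq:CT}. The formula $\tau(\sum_k x_k\otimes W_k)=\Tr x_0$ now defines a semifinite normal trace, and $N(E)=\tau(1_{(-\infty,E]}(\mathcal H))$.

Let $\mathcal W$ be the Banach algebra of series $\sum_kx_k\otimes W_k$ with bounded operators $x_k$ on $\mathfrak h$, with norm $\sum_k\|x_k\|e^{Y|k|}$. For $|y|\le Y$, the complexification \eqref{def:ay} is a contractive homomorphism from $\mathcal W$ to the bounded operators. Put
\[
Z(E):=1-(E+\mu)\mathcal R=(\mathcal H-E)(\mathcal H+\mu)^{-1}\in\mathcal W .
\]
The weights $e^{y\cdot x}$ and $e^{y\cdot\lfloor x\rfloor}$ are comparable. So, by \eqref{eq:CT}, $Z(E)_y$ is similar to $(\mathcal H_y-E)(\mathcal H_y+\mu)^{-1}$.

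Since the $\mathcal R_k$ are compact, there is an orthogonal projection $\Pi$ on $\mathfrak h$, of finite rank $m$, such that
\[
\|(E+\mu)(1-\Pi)\mathcal R(1-\Pi)\|_{\mathcal W}\le\tfrac12\qquad\text{for }|E-E_0|\le1 .
\]
Write $Z(E)=(Z_{ij})$ as a $2\times2$ block matrix with respect to $\Pi$ and $1-\Pi$. The block $Z_{22}$ is inverted by a Neumann series converging in $\mathcal W$. Hence the Schur complement
\[
a(E):=Z_{11}-Z_{12}Z_{22}^{-1}Z_{21}
\]
is an $m\times m$ lattice operator. It is analytic on $\Omega=\{|y|<Y\}$ and depends continuously on $E$ in $\mathcal W$. For $y\in\Omega$,
\begin{equation}\label{eq:equiv}
a(E)_y\text{ is invertible}\iff\mathcal H_y-E\text{ has a bounded inverse}.
\end{equation}

\subsubsection{Proof of parts (a) and (b)}
By \eqref{eq:equiv}, $a(E_0)_{y_*}$ is invertible, so $a(E_0)$ is non-degenerate. Theorem \ref{thm:LDT} and \eqref{eq:equiv} give (a) for $|y|<Y$, and $Y$ is arbitrarily large.

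Now let $E_0$ be real. By \eqref{eq:lower} with $y=y_*$, the operators $a(E)$ satisfy \eqref{eq:norm} at $y_0=0$, uniformly for $E$ near $E_0$. By Proposition \ref{prop:rate} and a covering argument, it suffices to show that, for such real $E$ and small $\eta$,
\begin{equation}\label{eq:compare}
\tau(P)\le\tau(Q),\qquad\text{where }P=1_{[E-\eta,E+\eta]}(\mathcal H),\quad Q=1_{[0,C_2\eta]}(|a(E)|)\oplus0,
\end{equation}
with $C_2$ independent of $E$ and $\eta$.

Let $\psi=(\psi_1,\psi_2)$ be a nonzero vector in the range of $P$, and let $Z(E)\psi=(r_1,r_2)$. Then $\|Z(E)\psi\|\le\eta\|\psi\|$, and
\[
\psi_2=Z_{22}^{-1}(r_2-Z_{21}\psi_1),\qquad a(E)\psi_1=r_1-Z_{12}Z_{22}^{-1}r_2 .
\]
For small $\eta$, the first identity gives $\|\psi\|\le C\|\psi_1\|$, so $\psi_1\ne0$. The second then gives $\|a(E)\psi_1\|\le C_2\eta\|\psi_1\|$, so $Q\psi\ne0$. Thus $Q$ is injective on the range of $P$. By the polar decomposition of $QP$, the projection $P$ is equivalent to a subprojection of $Q$. This proves \eqref{eq:compare}. \qed

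\subsection{Proof of Theorem \ref{thm:sharp}}
Let $\alpha\in(0,1)$ be the irrational number whose continued fraction denominators satisfy $q_0=1$, $q_1=2$ and $q_{s+1}=q_s^3+q_{s-1}$. Then $q_s^3\le q_{s+1}\le2q_s^3$. For $q_s\le j<q_{s+1}$ we have
\[
\|j\alpha\|_\T\ge\frac1{2q_{s+1}}\ge\frac1{4j^3}.
\]
Put $\theta=(\theta_1,\theta_2,\alpha)$. For almost every $(\theta_1,\theta_2)$ and every $\varepsilon>0$ there is $c>0$ such that $\|k\cdot\theta\|_\T\ge c|k|^{-3-\varepsilon}$ for all $k\in\Z^3\setminus\{0\}$. Indeed, for $k_1=k_2=0$ we have just checked this, and for the other $k$ it follows from the Borel--Cantelli lemma. By Khintchine's transference principle \cite[Chapter V]{C}, this property is equivalent to \eqref{def:Roth}. Fix such a $\theta$, and let
\[
H=a^*a,\qquad a=W_{e_1}+W_{e_2}-1 .
\]
Comparing moments as before, $N$ is the IDS of the ergodic family $a(x)^*a(x)$ on $\ell^2(\Z)$, where
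\[
(a(x)\psi)(j)=\psi(j+1)-\big(1-e^{2\pi i(x+j\alpha)}\big)\psi(j),\qquad x\in\T .
\]
We construct many approximate null vectors of $a(x)$, in the spirit of the wave packet pseudomodes of \cite{TC}. Write $q=q_s$, $q'=q_{s+1}$, $T=q'/q$ and $n=\lfloor q'/2\rfloor$, and let
\[
S_j(x)=\sum_{l=0}^{j-1}\log\big|1-e^{2\pi i(x+l\alpha)}\big| .
\]
The following estimate is proved in Appendix \ref{app:sums}.

\begin{prop}\label{prop:sums}
There is $c>0$ such that, for all large $s$, the set
\[
\mathcal G=\{x\in\T:\ S_n(x)\ge T/40,\ \ S_{q'}(x)\le T/80\}
\]
has measure at least $c$.
\end{prop}

For $x\in\mathcal G$, let $\psi(j)=\prod_{l=0}^{j-1}(1-e^{2\pi i(x+l\alpha)})$ for $0\le j\le q'$, and $\psi(j)=0$ otherwise. Then $a(x)\psi$ is supported on $\{-1,q'\}$, and
\[
\|a(x)\psi\|\le1+2e^{T/80},\qquad\|\psi\|\ge e^{T/40}.
\]
So $\|a(x)\psi\|^2\le\eta_s\|\psi\|^2$, where $\eta_s:=9e^{-T/40}$.

For almost every $x$, the set of $j$ with $x+j\alpha\in\mathcal G$ has density at least $c$. It contains a $(q'+2)$-separated subset of lower density at least $c/(q'+2)$. To each $j$ in this subset we attach the vector $\psi$ for the phase $x+j\alpha$, translated by $j$. These vectors have disjoint supports, and so do their images under $a(x)$. The min-max principle on long intervals gives
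\[
N(\eta_s)-N(-\eta_s)=N(\eta_s)\ge\frac c{q'+2}.
\]
Since $T\ge q^2$, we have $q'\le2T^{3/2}$. Also $\log(1/\eta_s)\ge T/80$ for large $s$. The theorem follows. \qed

\appendix
\section{Proof of Proposition \ref{prop:Thomas}}\label{app:Thomas}
Absorbing the mean of $V$ into $E$, we may assume that $V$ has mean zero. Let $b=|\bB|$, $\nu=\bB/b$ and $y=s\nu$, where $s>0$ is defined by $s^2=2Jb-\Re E$ for a large integer $J$. Write $\mathcal H_y-E=D+V$. Let $\xi$ be the momentum along $\nu$. It commutes with the Landau Hamiltonian of the plane $\nu^\perp$, whose eigenvalues are $(2j+1)b$, $j\ge0$. In their joint spectral representation, $D$ is multiplication by
\[
(2j+1)b+(\xi+is)^2-E=(2j+1-2J)b+\xi^2+i(2s\xi-\Im E).
\]
Fix $0<\delta\le\sqrt{b/2}$, and let $P_\delta$ be the projection onto $|\xi|\le\delta$. For $|\xi|\le\delta$ the real part has modulus at least $b/2$. For $|\xi|>\delta$ the imaginary part has modulus at least $2s\delta-|\Im E|$. Therefore $\|D^{-1}\|\le2/b$ for large $J$, and
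\[
\|D^{-1}(1-P_\delta)\|\to0\qquad\text{as }J\to\infty .
\]

Given $\varepsilon>0$, choose a trigonometric polynomial $V_1$ with mean zero and $\|V-V_1\|_\infty\le\varepsilon$. Multiplication by $e^{2\pi ik\cdot x}$ shifts $\xi$ by $2\pi k\cdot\nu$. This is nonzero for $k\ne0$, by rational independence. Hence $P_\delta V_1P_\delta=0$ for small $\delta$. Since $P_\delta$ commutes with $D$,
\[
\limsup_{J\to\infty}\|D^{-1}VD^{-1}\|\le4\varepsilon/b^2 .
\]
As $\varepsilon$ is arbitrary, $\|(VD^{-1})^2\|<1$ for large $J$. Then $D+V=(1+VD^{-1})D$ has a bounded inverse. \qed

\section{Proof of Proposition \ref{prop:sums}}\label{app:sums}
Let $w(k)=\min(q',\|k\alpha\|_\T^{-1})$. For $1\le j\le q'$, the function $S_j$ has mean zero, and
\begin{equation}\label{eq:Shat}
|\hat S_j(k)|=\frac{|\sin\pi jk\alpha|}{2|k|\,|\sin\pi k\alpha|}\le\frac{w(k)}{|k|},\qquad k\ne0 .
\end{equation}
When $k$ runs over $q'$ consecutive integers, the points $k\alpha$ are $(2q')^{-1}$-separated in $\T$. So the sum of $w(k)^2$ over any such block is at most $Cq'^2$.

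It follows that the frequencies $|k|\ge q'$ contribute at most $C$ to $\|S_j\|_{L^2}^2$, and the frequencies $q\le|k|<q'$ contribute at most $CT^2$. For $0<|k|<q$ we have $w(k)\le2q\le2T$. Hence
\[
\|S_n\|_{L^2}\le CT .
\]
For $j=q'$ and $0<|k|<q'$, we use $|\sin\pi q'k\alpha|\le\pi|k|/q'$ and $\|k\alpha\|_\T^{-1}\le2w(k)$. These give $|\hat S_{q'}(k)|\le Cw(k)/q'$, and therefore
\[
\|S_{q'}\|_{L^2}\le C .
\]

Since $n\|q\alpha\|_\T\le1/2$, the identity in \eqref{eq:Shat} gives $|\hat S_n(q)|\ge n/(\pi q)\ge T/10$. As $S_n$ has mean zero,
\[
\frac T{20}\le\frac12\|S_n\|_{L^1}=\int_\T\max(S_n,0)\,dx\le\frac T{40}+CT\,\big(\mes\{S_n\ge T/40\}\big)^{1/2}.
\]
So $\mes\{S_n\ge T/40\}$ is bounded below by a positive constant. By Chebyshev's inequality, $\mes\{S_{q'}>T/80\}\le CT^{-2}$, which tends to $0$. \qed

\end{document}
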